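\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\supp}{supp}

\title[Non-uniqueness for the defocusing cubic wave equation]{Non-uniqueness for the defocusing cubic wave equation in the critical Lebesgue space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study weak solutions of the defocusing cubic wave equation in three or more space dimensions. Every solution that is continuous in time with values in $L^3$, including the zero solution, branches at any given point of spacetime into infinitely many solutions of the same class. In three dimensions, this shows that unconditional uniqueness fails in the scale-invariant space $C_tL^3_x$, even for arbitrarily small solutions.
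\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq3$, let $I\subset\R$ be an open interval, and write $\Box=\partial_t^2-\Delta$. This paper concerns real-valued solutions of
\begin{equation}\label{eq-main}
\Box u(t,x)+u^3(t,x)=0,\qquad (t,x)\in I\times\R^n.
\end{equation}
A \emph{weak solution} is a function $u\in L^3_{\loc}(I\times\R^n)$ that satisfies \eqref{eq-main} in the sense of distributions. For $n=3$, the space $L^3(\R^3)$ has a second role, since its norm is invariant under the scaling $u\mapsto\lambda u(\lambda t,\lambda x)$ of the equation. This leads to the following question.

\smallskip
\emph{Uniqueness Problem.} Is a weak solution of \eqref{eq-main} determined by its Cauchy data? Is this true at least for solutions in the critical class $C(I;L^3(\R^3))$?

\smallskip
For $n=3$, uniqueness holds among solutions in $L^4_{\loc}$. Without that assumption it is known to fail when the nonlinearity has the opposite, focusing, sign. Our goal is to answer both questions in the negative for the defocusing equation \eqref{eq-main}.

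\subsection{Uniqueness of weak solutions of semilinear equations.}
The global theory of \eqref{eq-main} on $\R^3$ goes back to J\"orgens \cite{Jor}. The Cauchy problem is locally well-posed in $\dot H^{1/2}\times\dot H^{-1/2}$, with uniqueness in the auxiliary space $L^4_{t,x}$, see \cite{Str,LS}. Whether auxiliary spaces can be dispensed with is Kato's question of unconditional uniqueness \cite{Kato}. For wave equations in Sobolev spaces it was studied in \cite{Pl,MP}.

The space $C_tL^3_x(\R^3)$ is well understood for parabolic equations with the same scaling. It is a uniqueness class for the Navier--Stokes equations \cite{FLT}, but not for the focusing cubic heat equation \cite{NS,Ter}. In the elliptic case the defocusing sign gives uniqueness under the weakest possible assumption: $-\Delta u+u^3=f$ has at most one solution in $L^3_{\loc}(\R^n)$, see \cite{Bre}.

The closest earlier result is an example that goes back to Lindblad \cite{Lin}. The function equal to $\sqrt2/t$ for $t>|x|$, and to zero elsewhere, solves the focusing equation $\Box u=u^3$ on $\R^{1+3}$. It is cut out of the singular solution $\sqrt2/t$ of $u''=u^3$, which has no real counterpart for \eqref{eq-main}. Moreover, its $L^3$ norm jumps at $t=0$. Christ \cite{Chr} proved non-uniqueness for periodic nonlinear Schr\"odinger equations in Sobolev spaces of negative order, where the nonlinear term is not an integrable function and has to be defined by a limiting procedure. We know of no earlier example of two weak solutions of \eqref{eq-main} with the same past.

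Our starting point is an idea from inverse problems. Avdonin, Lassas, Lu, Nursultanov and Oksanen \cite{ALLNO} recover the coefficient of a cubic nonlinearity on a metric tree from the interaction of geometric optics solutions. The product of the waves has a non-oscillating part that concentrates at a chosen point, and the emission times are arranged so that other crossings do no harm. Their work builds on the artificial point sources of Kurylev, Lassas and Uhlmann \cite{KLU}. We use such an interaction to cancel the error of an approximate solution, instead of using it to read off a coefficient.

The generation of a mean field by oscillations is known in nonlinear optics as rectification \cite{JMR}, and spherical nonlinear pulses were analyzed in \cite{CR}. The iterative removal of an error by ever finer perturbations comes from fluid dynamics \cite{Sch,Shn,DS}. In particular, Shnirelman \cite{Shn} imitates a given force by a more rapidly oscillating one. Concentration of the perturbations in space and in time was exploited in \cite{BV,CL}.

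\subsection{Main result}
We write $\|\cdot\|_q$ for the $L^q$ norm in the space variables. The causal future of a compact set $K\subset\R^{1+n}$ is
\[
J^+(K)=\{(t,x): |x-x_0|\leq t-t_0\ \text{ for some }(t_0,x_0)\in K\}.
\]

\begin{theorem}\label{thm-branch}
Let $n\geq3$, let $v\in C(I;L^3_{\loc}(\R^n))$ be a weak solution of \eqref{eq-main}, and let $(t_0,x_0)\in I\times\R^n$. Then there are pairwise distinct weak solutions $u_1,u_2,\dots$ on $I\times\R^n$ such that
\[
u_k-v\in C(I;L^3(\R^n)),\qquad u_k=v\ \text{ outside the cone }\{|x-x_0|\leq t-t_0\},
\]
and $\|u_k(t)-v(t)\|_3\to0$ as $k\to\infty$, locally uniformly in $t\in I$.
\end{theorem}

Taking $v=0$ gives nonzero solutions in $C(\R;L^3(\R^n))$ that vanish for $t\leq0$. For $n=3$ one can also take the global solution with any given data in $H^1\times L^2$. Theorem \ref{thm-branch} is a consequence of an approximation result.

\begin{theorem}\label{thm-approx}
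Let $n\geq 3$ and let $K\subset I\times\R^n$ be compact. Suppose that $v\in C(I;L^3_{\loc}(\R^n))$, and that $R=\Box v+v^3$ belongs to $C(I;L^1(\R^n))$ and is supported in $J^+(K)$. For every $T_0\in I$ and $\delta>0$ there is a weak solution $u$ of \eqref{eq-main} such that $u-v$ belongs to $C(I;L^3(\R^n))$, is supported in $J^+(K)$, and satisfies
\[
\|u(t)-v(t)\|_2\leq\delta,\qquad
\|u(t)-v(t)\|_3\leq3\sup_{s\leq t}\|R(s)\|_1^{1/3}+\delta,\qquad t\leq T_0.
\]
\end{theorem}

Thus every function in $C_c^\infty(I\times\R^n)$ is a limit in $C(I;L^2)$ of weak solutions with vanishing past.

\begin{remark}
We do not claim any positive Sobolev regularity for the new solutions. For $n=3$ and $v\in L^4_{\loc}$ they do not belong to $L^4_{\loc}$, see Section \ref{sec-direct}. The paper does not decide uniqueness in $L^q_{\loc}$ for $3<q<4$, or in $C_t\dot H^{1/2}$. Nor does it address finite-energy solutions of energy-supercritical equations.
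\end{remark}

The proof rests on a logarithmic gain in three dimensions. A spherical pulse of thickness $r$ and amplitude $\kappa/|x|$ can be emitted by a source whose $L^1_{t,x}$ norm is of order $\kappa r$. The cube of the pulse has integral of order $\kappa^3r\log(1/r)$, and almost all of it lies near the point of emission. Many such pulses therefore imitate a prescribed source, at the price of a source that is much smaller in $L^1$.

The main difficulty is that the cubes approximate the prescribed source only weakly. The discrepancy must be absorbed by a wave that is small in $L^3$ at every time, and the pulses must not interact appreciably with each other. The construction also works for the focusing sign and with lower order terms, see Remark \ref{rem-other}.

\smallskip
Section \ref{sec-prel} collects two facts about radial functions. In Section \ref{sec-go} we introduce the pulses and arrange them on a lattice, and in Section \ref{sec-int} we compute their cubic interaction. The theorems are proved in Section \ref{sec-proof}. Section \ref{sec-direct} recalls the uniqueness statement in $L^4$.

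\section{Preliminaries and the linear wave equation}\label{sec-prel}

\subsection{Notation}
In Sections \ref{sec-prel}--\ref{sec-int} the space dimension is three. Let $E$ be the retarded solution operator,
\begin{equation}\label{eq-kirchhoff}
EF(t,x)=\int_{\R^3}\frac{F(t-|x-x'|,x')}{4\pi|x-x'|}\,dx'.
\end{equation}
If $F$ is smooth and supported in $J^+(K)$ for a compact $K$, then so is $EF$, and $\Box EF=F$.

We fix $\zeta\in C^\infty(\R;[0,1])$ with $\zeta=0$ on $(-\infty,1/2]$ and $\zeta=1$ on $[1,\infty)$. We also fix $P\in C_c^\infty((0,1))$ with
\[
P\geq0,\qquad 4\pi\int P(s)^3\,ds=1.
\]
The symbol $C_0$ denotes constants that depend only on $\zeta$ and $P$.

\subsection{Radial functions}

\begin{lemma}\label{lem-radial}
Let $r>0$, $g\in C_c^\infty(\R)$, $\rho=|x|$, and $F(t,x)=g(t-\rho)\zeta(\rho/r)^3\rho^{-3}$. Then, for $\rho>0$,
\begin{equation}\label{eq-radial}
EF(t,x)=\int_0^\infty g(t-\rho-2b)\,\Phi(b,\rho)\,db,\qquad
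\Phi(b,\rho)=\frac1\rho\int_b^{b+\rho}\frac{\zeta(\sigma/r)^3}{\sigma^2}\,d\sigma.
\end{equation}
The kernel satisfies
\begin{equation}\label{eq-kernel}
0\leq\Phi(b,\rho)\leq\frac{9}{(b+r)(b+r+\rho)},\qquad\text{and}\qquad
\Phi(b,\rho)=\frac1{b(b+\rho)}\quad\text{for }b\geq r.
\end{equation}
\end{lemma}

\begin{proof}
Put $\chi(\sigma)=\zeta(\sigma/r)^3\sigma^{-2}$ and $X(b)=\int_b^\infty\chi$. The function $\rho EF$ is the unique solution of
\[
(\partial_t^2-\partial_\rho^2)w=g(t-\rho)\chi(\rho),\quad\rho>0,
\]
that vanishes at $\rho=0$ and for large negative $t$. The integral in \eqref{eq-radial}, multiplied by $\rho$, equals
\[
\int_0^\infty g(t-\rho-2b)X(b)\,db-\int_\rho^\infty g(t+\rho-2b)X(b)\,db .
\]
This expression has the same vanishing properties. Its first term depends only on $t-\rho$. Applying $\partial_t-\partial_\rho$ to the second integral gives $g(t-\rho)X(\rho)$, and applying $\partial_t+\partial_\rho$ to that gives $-g(t-\rho)\chi(\rho)$. This proves \eqref{eq-radial}. Finally, $\chi(\sigma)\leq9(\sigma+r)^{-2}$ for all $\sigma\geq 0$, and $\chi(\sigma)=\sigma^{-2}$ for $\sigma\geq r$, which gives \eqref{eq-kernel}.
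\end{proof}

\begin{lemma}\label{lem-bipolar}
Let $a\neq a'$ be points of $\R^3$, and let $f,g\geq0$ be measurable on $(0,\infty)$. Then
\[
\int_{\R^3}\frac{f(|x-a|)}{|x-a|}\,\frac{g(|x-a'|)}{|x-a'|}\,dx\leq\frac{2\pi}{|a-a'|}\int_0^\infty f\int_0^\infty g.
\]
\end{lemma}

\begin{proof}
Use as coordinates $\rho=|x-a|$, $\rho'=|x-a'|$ and the angle $\varphi$ around the line through $a$ and $a'$. The volume element is $|a-a'|^{-1}\rho\rho'\,d\rho\,d\rho'\,d\varphi$, and $(\rho,\rho')$ ranges over a subset of $(0,\infty)^2$.
\end{proof}

\section{Geometric optics for spherical pulses}\label{sec-go}

For $r>0$ and $\rho=|x|$, define the outgoing pulse
\[
p(t,x)=\frac{\zeta(\rho/r)}{\rho}\,P\Big(\frac{t-\rho}{r}\Big).
\]
It is smooth and supported in $\{r/2\leq\rho\leq t\leq\rho+r\}$.

\begin{lemma}\label{lem-pulse}
The function $\Box p$ vanishes unless $0\leq t\leq2r$. Moreover,
\[
\|\Box p(t)\|_1\leq C_0,\qquad \|p(t)\|_3^3\leq\frac{5r}{r+t},\qquad t\geq0.
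\]
\end{lemma}

\begin{proof}
We have
\[
\Box p=\frac1{\rho r^2}\Big(2\zeta'\Big(\frac\rho r\Big)P'\Big(\frac{t-\rho}r\Big)-\zeta''\Big(\frac\rho r\Big)P\Big(\frac{t-\rho}r\Big)\Big).
\]
This is bounded by $C_0r^{-3}$ and supported in $\{\rho\leq r,\ 0\leq t\leq2r\}$. On the support of $p$ we have $\rho\geq\max(r/2,t-r)\geq(r+t)/5$. Hence
\[
\|p(t)\|_3^3\leq\frac{5}{r+t}\,4\pi\int P\Big(\frac{t-\rho}{r}\Big)^3d\rho=\frac{5r}{r+t}.\qedhere
\]
\end{proof}

\subsection{Pulses on a lattice}
Fix $T,M\geq1$. Let $\HH$ be the set of smooth functions on $\R^{1+3}$ that are supported in $\{0\leq t\leq T,\ |x|\leq T\}$ and have $C^1$ norm at most $M$.

There are two free parameters, an amplitude $\kappa\in(0,1)$ and a mesh size $\ell>0$. We always assume that $\ell$ is small, depending on $\kappa$ and $T$. Until the end of Section \ref{sec-int} we use the following conventions.
\begin{itemize}
\item The time $t$ lies in $[0,T]$.
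\item Constants $C$, and constants in $O(\cdot)$, depend only on $T$ and $M$. In particular they do not depend on $\kappa$ or $\ell$.
\item The symbol $o(1)$ denotes a quantity that tends to zero as $\ell\to0$ with $\kappa,T,M$ fixed. The convergence is uniform in $t$ and in the functions from $\HH$ that are involved.
\end{itemize}
Define the period $h$ and the thickness $r$ by
\begin{equation}\label{eq-param}
\Lambda=\ell^{-5},\qquad h=e^{-\Lambda},\qquad r=\kappa^{-3}\ell^8h,
\qquad\text{so that}\qquad \frac{\kappa^3r}{h}=\frac{\ell^3}{\Lambda}.
\end{equation}

Let $x_1,\dots,x_J$ be the points of $\ell\Z^3$ with $|x|\leq T$. Then $J\leq C\ell^{-3}$. We write $\rho_j=|x-x_j|$, and we let $j(x)$ be the smallest index that minimizes $\rho_j$. Note that
\begin{equation}\label{eq-far}
\rho_j\geq\ell/2\qquad\text{for }j\neq j(x).
\end{equation}
Each point $x_j$ emits one pulse per period, and the points take turns:
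\[
t_{j,k}=\Big(k+\frac jJ\Big)h,\qquad p_{j,k}(t,x)=p(t-t_{j,k},x-x_j),\qquad k\in\Z.
\]
The times $t_{j,k}$ enumerate the progression $(h/J)\Z$ without repetition. By \eqref{eq-param},
\begin{equation}\label{eq-sparse}
rJ/h\leq C\kappa^{-3}\ell^5=o(1).
\end{equation}
Therefore the functions $\Box p_{j,k}$ have disjoint supports in time. For fixed $j$, the pulses $p_{j,k}$ have disjoint supports in spacetime. Comparison with the harmonic series gives, for $L\geq h$,
\begin{equation}\label{eq-harmonic}
\sum_{j,k:\ 0\leq t-t_{j,k}\leq L}\frac r{r+t-t_{j,k}}\leq1+\frac{rJ}h\Big(1+\log\frac{LJ}h\Big).
\end{equation}

Let $\tau_j(s)\in[0,h)$ be the time that has elapsed at time $s$ since the latest $t_{j,k}\leq s$. Put
\[
\theta_j(s)=\frac r{r+\tau_j(s)},\qquad
B_j(t,x)=\frac{\theta_j(t-\rho_j)}{r+\rho_j}\,\mathbf 1_{\{\rho_j\leq T\}},\qquad
B'(t,x)=\sum_{j\neq j(x)}B_j(t,x).
\]
The envelope $B_j$ will dominate both the pulses from $x_j$ and the fluctuating part of the wave that their cubes generate. On the support of $p_{j,k}$ we have $\theta_j(t-\rho_j)\geq1/2$ and $\rho_j\geq r/2$. Hence
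\begin{equation}\label{eq-dom}
\sum_{k:\ t_{j,k}\geq0}p_{j,k}\leq C_0B_j.
\end{equation}

\begin{lemma}\label{lem-envelope}
We have
\[
\Big\|\sum_jB_j(t)\Big\|_2=o(1),\qquad \|B'(t)\|_3=o(1),\qquad\Big\|\sum_jB_j(t)\Big\|_3\leq C\kappa^{-1}+o(1).
\]
\end{lemma}

\begin{proof}
The function $\theta_j$ is $h$-periodic, and its integral over a period is $r\log(1+h/r)$. For small $\ell$ this yields
\[
\int_0^T\theta_j(t-\rho)\,d\rho\leq(T+1)\kappa^{-3}\ell^8\log(1+\ell^{-8})\leq\ell^{15/2}.
\]
Since $\theta_j\leq1$, it follows that $\|B_j(t)\|_2^2\leq4\pi\ell^{15/2}$. For $i\neq j$, Lemma \ref{lem-bipolar} gives $\int B_iB_j\,dx\leq2\pi\ell^{14}$. Thus
\[
\Big\|\sum_jB_j(t)\Big\|_2^2\leq C\big(J\ell^{15/2}+J^2\ell^{14}\big)\leq C\ell^{9/2}.
\]
By \eqref{eq-far}, $B'\leq2J/\ell\leq C\ell^{-4}$. Hence $\|B'(t)\|_3^3\leq C\ell^{-4}\ell^{9/2}=o(1)$.

For the last claim, we split the radial integral according to the latest emission time. Writing $D=t-t_{j,k}$, we obtain
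\[
\|B_j(t)\|_3^3\leq4\pi\sum_{k:\ 0\leq D\leq T+1}\ \int_0^D\Big(\frac r{r+D-\rho}\Big)^3\frac{d\rho}{r+\rho}.
\]
The part of the integral with $\rho\geq D/2$ is at most $r/(r+D)$. The part with $\rho\leq D/2$ is at most $8(r/(r+D))^3\log(1+D/r)\leq8r/(r+D)$. Summing over $j$ and using \eqref{eq-harmonic} and \eqref{eq-sparse}, we get
\[
\sum_j\|B_j(t)\|_3^3\leq C(1+\kappa^{-3}\ell^5\Lambda)\leq C\kappa^{-3}.
\]
Since $\sum_jB_j=B_{j(x)}+B'$ and $B_{j(x)}^3\leq\sum_jB_j^3$, the claim follows.
\end{proof}

\section{Cubic interaction of the pulses}\label{sec-int}

For $H\in\HH$ define
\[
G_j[H]=\kappa^3\sum_kH(t_{j,k},x_j)\,p_{j,k}^3,\qquad G[H]=\sum_jG_j[H].
\]
The sums are finite and linear in $H$. We will show that $G[H]$ and $H$ generate almost the same wave. We start with a single point $x_j$, which acts like a point source of strength $\ell^3H(t,x_j)$.

\begin{lemma}\label{lem-train}
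Let $\Gamma(\rho)=(\Lambda\rho)^{-1}\log(1+\rho/h)$. For $H\in\HH$ and $x\neq x_j$,
\begin{equation}\label{eq-train}
EG_j[H](t,x)=\frac{\ell^3}{4\pi}H(t-\rho_j,x_j)\,\Gamma(\rho_j)+O\big(\kappa^3B_j(t,x)\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $\rho=\rho_j$ and $s=t-\rho$. All terms vanish when $\rho>T$, so we assume $\rho\leq T$. Put $\beta_k=(s-t_{j,k})/2$. These numbers form a progression with step $h/2$. By Lemma \ref{lem-radial},
\[
EG_j[H](t,x)=\kappa^3\sum_kH(t_{j,k},x_j)I_k,\qquad
I_k=\int_0^\infty P\Big(\frac{2(\beta_k-b)}r\Big)^3\Phi(b,\rho)\,db.
\]
The integrand is supported in $\beta_k-r/2\leq b\leq\beta_k$. Only indices with $0<\beta_k\leq T$ contribute, because $H$ vanishes at negative times.

At most two indices satisfy $0<\beta_k<h$. For them $2\beta_k\geq\tau_j(s)$, so that $b+r\geq(r+\tau_j(s))/2$ on the support of the integrand. Then \eqref{eq-kernel} gives $I_k\leq C_0B_j$.

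For $h\leq\beta_k\leq T$ we have $b\geq r$ on the support. The second formula in \eqref{eq-kernel} and the normalization of $P$ give
\[
I_k=\frac r{8\pi}\,\frac{1+O(r/\beta_k)}{\beta_k(\beta_k+\rho)},
\]
while $H(t_{j,k},x_j)=H(s,x_j)+O(\beta_k)$. The total contribution of these two error terms to $\sum_k H(t_{j,k},x_j)I_k$ is at most
\[
\frac{Cr}{h+\rho}\sum_{h\leq\beta_k\leq T}\Big(\frac r{\beta_k^2}+1\Big)\leq\frac{Cr}{h(h+\rho)}.
\]
By monotonicity of the summand,
\begin{align*}
\sum_{h\leq\beta_k\leq T}\frac1{\beta_k(\beta_k+\rho)}
&=\frac2h\int_h^T\frac{d\beta}{\beta(\beta+\rho)}+O\Big(\frac1{h(h+\rho)}\Big)\\
&=\frac{2}{h\rho}\log\Big(1+\frac\rho h\Big)+O\Big(\frac1{h(h+\rho)}\Big).
\end{align*}
In the last step we used $\rho^{-1}\log(1+\rho/T)\leq C/(h+\rho)$. Altogether,
\[
EG_j[H](t,x)=\frac{\kappa^3r}{4\pi h}\,H(s,x_j)\,\frac{\log(1+\rho/h)}{\rho}
+O\Big(\kappa^3B_j+\frac{\kappa^3r}{h(h+\rho)}\Big).
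\]
Since $r\leq h$ and $\theta_j\geq r/(2h)$, we have $r/(h(h+\rho))\leq2B_j$. Now \eqref{eq-train} follows from \eqref{eq-param}.
\end{proof}

\begin{proposition}\label{prop-source}
For $H\in\HH$,
\[
\big\|E\big(G[H]-H\big)(t)\big\|_3\leq C\kappa^2+o(1).
\]
\end{proposition}

\begin{proof}
We sum \eqref{eq-train} over $j$. By Lemma \ref{lem-envelope}, the sum of the error terms has $L^3$ norm at most $C\kappa^2+o(1)$.

Consider next the main term with $j=j(x)$. For $0<\rho\leq T$ we have $\Gamma(\rho)\leq C/(h+\rho)$. The cube of the $L^3$ norm of this term is therefore at most
\[
CJ\ell^9\int_0^T\frac{\rho^2\,d\rho}{(h+\rho)^3}\leq C\ell^6\Lambda=C\ell.
\]

In the remaining main terms we may assume $\ell/2\leq\rho_j\leq T$, by \eqref{eq-far}. In this range
\[
\rho_j\Gamma(\rho_j)=1+\Lambda^{-1}\log(h+\rho_j)=1+o(1).
\]
For $d\geq\ell$, counting lattice points gives
\begin{equation}\label{eq-count}
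\sum_{j\neq j(x),\ \rho_j\leq d}\ \frac{\ell^3}{\rho_j}\leq C_0d^2.
\end{equation}
Hence, up to a uniform error $o(1)$, the remaining terms add up to
\[
\sum_{j\neq j(x)}\ell^3\,\frac{H(t-\rho_j,x_j)}{4\pi\rho_j}.
\]
This is a Riemann sum for the integral \eqref{eq-kirchhoff} defining $EH(t,x)$. For fixed $d>0$, the ball $|x'-x|\leq d$ contributes $O(d^2)$ to both the sum and the integral, by \eqref{eq-count}. Outside this ball the integrand is bounded and Lipschitz, uniformly in $t$, $x$ and $H$. So the sum equals $EH(t,x)+o(1)$ uniformly in $x$. Both functions vanish for $|x|>2T$, and hence their difference is $o(1)$ in $L^3$.
\end{proof}

We now define the wave whose cube is close to $-G[S^3]$. For $S\in\HH$ let
\begin{equation}\label{eq-Y}
y_j=-\kappa\sum_kS(t_{j,k},x_j)\,p_{j,k},\qquad Y[S]=\sum_jy_j.
\end{equation}
The pulses from a single point are disjoint, so $\sum_jy_j^3=-G[S^3]$.

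\begin{proposition}\label{prop-wave}
For $S\in\HH$, the function $Y=Y[S]$ satisfies
\begin{gather}
\|\Box Y(t)\|_1\leq C\kappa,\qquad\|Y(t)\|_2=o(1),\qquad
\big\|Y(t)^3+G[S^3](t)\big\|_1=o(1),\label{eq-Y-small}\\
\|Y(t)\|_3^3\leq\frac5\Lambda\sum_{1\leq m\leq T/h}\frac{\|S(t-mh)\|_3^3}{m}+C\kappa^3+o(1).\label{eq-Y-L3}
\end{gather}
\end{proposition}

Note that
\begin{equation}\label{eq-weights}
\frac1\Lambda\sum_{1\leq m\leq T/h}\frac1m\leq\frac{1+\log T+\Lambda}{\Lambda}\leq2 .
\end{equation}
In particular, $\|Y(t)\|_3\leq C+o(1)$, with $C$ independent of $\kappa$.

\begin{proof}
At any given time at most one of the functions $\Box p_{j,k}$ is nonzero. So the first bound in \eqref{eq-Y-small} follows from Lemma \ref{lem-pulse}. By \eqref{eq-dom} we have $|y_j|\leq CB_j$, and the second bound follows from Lemma \ref{lem-envelope}.

Lemma \ref{lem-pulse} also gives
\[
\sum_j\|y_j(t)\|_3^3\leq5\kappa^3\sum_{j,k:\ t_{j,k}\leq t}|S(t_{j,k},x_j)|^3\,\frac r{r+t-t_{j,k}}.
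\]
We group the terms according to the integer part $m$ of $(t-t_{j,k})/h$. By \eqref{eq-harmonic} with $L=h$, and by \eqref{eq-sparse}, the group $m=0$ contributes at most $C\kappa^3+o(1)$. The groups with $m>T/h$ vanish.

Every other group contains one index $k=k(j)$ for each $j$, and $|t_{j,k(j)}-(t-mh)|\leq h$. By \eqref{eq-param}, its contribution is at most
\[
\frac5{m\Lambda}\sum_j\ell^3|S(t_{j,k(j)},x_j)|^3=\frac5{m\Lambda}\big(\|S(t-mh)\|_3^3+o(1)\big),
\]
uniformly in $m$. In view of \eqref{eq-weights}, the sum $\sum_j\|y_j(t)\|_3^3$ is bounded by the right-hand side of \eqref{eq-Y-L3}.

Write $Y=y_*+Y'$, where $y_*(t,x)=y_{j(x)}(t,x)$. Then $\|y_*(t)\|_3^3\leq\sum_j\|y_j(t)\|_3^3$, and
\[
|Y'|\leq\sum_{j\neq j(x)}|y_j|\leq CB'.
\]
Since $\|B'(t)\|_3=o(1)$, this proves \eqref{eq-Y-L3}. Finally,
\[
\Big|Y^3-\sum_jy_j^3\Big|\leq C\big(y_*^2B'+(B')^3\big),
\]
and H\"older's inequality gives the last bound in \eqref{eq-Y-small}.
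\end{proof}

\section{Non-uniqueness of weak solutions}\label{sec-proof}

We return to $\R^n$ with $n\geq3$. The following proposition is one step of the iteration.

\begin{proposition}\label{prop-step}
Let $K$, $v$ and $R$ be as in Theorem \ref{thm-approx}, and let $T_0\in I$ and $\delta>0$. There is $w\in C^\infty(\R^{1+n})$, supported in $J^+(K)$, such that
\[
\widetilde R=\Box(v+w)+(v+w)^3
\]
belongs to $C(I;L^1(\R^n))$, is supported in $J^+(K)$, and for $t\leq T_0$,
\begin{equation}\label{eq-step}
\|\widetilde R(t)\|_1\leq\delta,\qquad\|w(t)\|_2\leq\delta,\qquad
\|w(t)\|_3\leq3\sup_{s\leq t}\|R(s)\|_1^{1/3}+\delta.
\end{equation}
\end{proposition}

\begin{proof}
After a translation in time, the earliest points of $K$ lie on $\{t=0\}$. We may assume $T_0>0$. All functions in \eqref{eq-step} will vanish for $t<0$, so we consider $0\leq t\leq T_0$.

\emph{Step 1: Smoothing the error.} Let $\eta=\min(\delta/2,\delta^3/80)$. Multiply $R$ by a cutoff in time that equals one for $t\leq T_0$ and vanishes near the right end of $I$. Then convolve with a mollifier supported in the forward light cone. This gives $R^\sharp\in C_c^\infty(\R^{1+n})$, supported in $J^+(K)$ and as close to $R$ as we wish in $C([0,T_0];L^1)$.

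For $\epsilon>0$, the function $S=R^\sharp(\epsilon^2+(R^\sharp)^2)^{-1/3}$ is smooth and has the same support as $R^\sharp$. It satisfies $|S^3-R^\sharp|\leq\epsilon$. We can therefore fix $S\in C_c^\infty(\R^{1+n})$, supported in $J^+(K)$, with
\begin{equation}\label{eq-S}
\|R(t)-S(t)^3\|_1\leq\eta,\qquad t\leq T_0.
\end{equation}

\emph{Step 2: The perturbation.} Write the points of $\R^n$ as $(x,z)\in\R^3\times\R^{n-3}$, so that $\Box=\Box_{t,x}-\Delta_z$. If $n=3$, the variable $z$ is absent. Choose $T\geq\max(1,T_0)$ and $M$ such that, for every $z$, the functions $S$, $S^3$, $\Delta_zS$ and $\Delta_z(S^3)$ belong to $\HH$ as functions of $(t,x)$. Treating $z$ as a parameter, we set
\[
Y=Y[S],\qquad W=E\big(G[S^3]-S^3\big),\qquad w=Y+W.
\]
These functions are smooth. They are supported in $J^+(K)$, because every pulse with a nonzero coefficient is emitted from a point of $\supp S$.

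The estimates of Section \ref{sec-int} are uniform in $z$, and only a bounded set of $z$ is involved. So we may integrate them in $z$. From now on, norms are taken over $\R^n$. The constants $C$ may depend on $S$, $v$, $K$ and $T$, but not on $\kappa$ or $\ell$.

Propositions \ref{prop-source} and \ref{prop-wave}, together with \eqref{eq-weights} and \eqref{eq-S}, give
\begin{equation}\label{eq-YW}
\begin{gathered}
\|W(t)\|_3\leq C\kappa^2+o(1),\qquad \|Y(t)\|_2=o(1),\\
\|Y(t)\|_3^3\leq10\Big(\sup_{s\leq t}\|R(s)\|_1+\eta\Big)+C\kappa^3+o(1).
\end{gathered}
\end{equation}
By linearity, $\Delta_zY=Y[\Delta_zS]$ and $\Delta_zW=E\big(G[\Delta_z(S^3)]-\Delta_z(S^3)\big)$. The same propositions apply to these functions. Since $J^+(K)\cap\{t\leq T_0\}$ is compact, we obtain
\begin{equation}\label{eq-w-small}
\|w(t)\|_2+\|\Delta_zw(t)\|_1\leq C\kappa^2+o(1).
\end{equation}

\emph{Step 3: The new error.} We have $\widetilde R=R+\Box w+(v+w)^3-v^3$. This shows that $\widetilde R$ belongs to $C(I;L^1)$ and is supported in $J^+(K)$. Using $\Box_{t,x}W=G[S^3]-S^3$, we rewrite it as
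\begin{align*}
\widetilde R={}&(R-S^3)+\Box_{t,x}Y-\Delta_zw+\big(Y^3+G[S^3]\big)\\
&+3\big(v^2Y+vY^2\big)+\big((v+Y+W)^3-(v+Y)^3\big).
\end{align*}
By \eqref{eq-S}, \eqref{eq-Y-small} and \eqref{eq-w-small}, the first line has $L^1$ norm at most $\eta+C\kappa+o(1)$. By H\"older's inequality and \eqref{eq-YW}, the last bracket has $L^1$ norm at most $C\kappa^2+o(1)$.

It remains to estimate $v^2Y+vY^2$. Let $\Omega\subset\R^n$ be a ball that contains the sections of $J^+(K)$ for $t\leq T_0$. The set $\{v(t):0\leq t\leq T_0\}$ is compact in $L^3(\Omega)$. For any $\epsilon\in(0,1)$ we can therefore write $v=v'+v''$ on $\Omega$, where $|v'|\leq N_\epsilon$ and $\|v''(t)\|_{L^3(\Omega)}\leq\epsilon$ for all these $t$. The function $Y(t)$ is bounded in $L^3$ and tends to zero in $L^2$. Hence
\[
\limsup_{\ell\to0}\ \sup_{t\leq T_0}\big\|(v^2Y+vY^2)(t)\big\|_1\leq C\epsilon .
\]
As $\epsilon$ is arbitrary, this term is $o(1)$.

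We have shown that $\|\widetilde R(t)\|_1\leq\delta/2+C\kappa+o(1)$. Since $(10\eta)^{1/3}\leq\delta/2$, the bounds \eqref{eq-YW} also give
\[
\|w(t)\|_3\leq3\sup_{s\leq t}\|R(s)\|_1^{1/3}+\delta/2+C\kappa+o(1).
\]
Choosing first $\kappa$ and then $\ell$ sufficiently small, and recalling \eqref{eq-w-small}, we obtain \eqref{eq-step}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-approx}]
Let $T_0<T_1<T_2<\cdots$ be points of $I$ that tend to its right end. Put $\epsilon=\min(1,\delta/4)$ and $\delta_k=(2^{-k}\epsilon)^3$. Start with $v_0=v$. Given $v_{k-1}$, apply Proposition \ref{prop-step} with $T_k$ and $\delta_k$ to obtain $w_k$, and set $v_k=v_{k-1}+w_k$. The hypotheses of the proposition are reproduced at each step.

The errors $R_k=\Box v_k+v_k^3$ satisfy $\|R_k(t)\|_1\leq\delta_k$ for $t\leq T_k$. Consequently
\[
\|w_{k+1}(t)\|_3\leq3\delta_k^{1/3}+\delta_{k+1},\qquad t\leq T_k,\quad k\geq1.
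\]
So the series $\sum_kw_k$ converges in $L^3(\R^n)$, locally uniformly in $t\in I$. Its sum belongs to $C(I;L^3(\R^n))$ and is supported in $J^+(K)$.

Let $u=v+\sum_kw_k$. Then $v_k\to u$ in $L^3_{\loc}(I\times\R^n)$, so $v_k^3\to u^3$ in $L^1_{\loc}$. Since $R_k\to0$ in $L^1_{\loc}$, the function $u$ is a weak solution. For $t\leq T_0$ we have $\|u(t)-v(t)\|_2\leq\sum_k\delta_k\leq\delta$, and
\[
\|u(t)-v(t)\|_3\leq3\sup_{s\leq t}\|R(s)\|_1^{1/3}+\sum_{k\geq1}\big(3\delta_k^{1/3}+\delta_k\big)
\leq3\sup_{s\leq t}\|R(s)\|_1^{1/3}+\delta.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-branch}]
Let $K=\{(t_0,x_0)\}$. Choose $\phi\in C_c^\infty(I\times\R^n)$ supported in $J^+(K)$, with $\|\phi(t_1)\|_2=1$ for some $t_1\in I$. Put $v_k=v+4^{-k}\phi$. Since $v$ is a weak solution,
\[
\Box v_k+v_k^3=4^{-k}\Box\phi+v_k^3-v^3 .
\]
This function belongs to $C(I;L^1)$ and is supported in $\supp\phi$. Its $L^1$ norm is $O(4^{-k})$, uniformly in time.

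Choose times $T_k\geq t_1$ in $I$ that tend to its right end. Apply Theorem \ref{thm-approx} to $v_k$, with final time $T_k$ and $\delta=4^{-k-1}$. The resulting weak solutions $u_k$ equal $v$ outside $J^+(K)$, and $\sup_{t\leq T_k}\|u_k(t)-v(t)\|_3\to0$. Moreover,
\[
\tfrac34\,4^{-k}\leq\|u_k(t_1)-v(t_1)\|_2\leq\tfrac54\,4^{-k}.
\]
These intervals are pairwise disjoint and do not contain zero. So the $u_k$ differ from each other and from $v$.
\end{proof}

\begin{remark}\label{rem-other}
Both theorems remain valid if $u^3$ is replaced by $\pm u^3+\alpha u^2+\beta u$, with real constants $\alpha,\beta$. For the minus sign, change the sign of $y_j$ in \eqref{eq-Y}. The lower order terms add $\alpha(2vw+w^2)+\beta w$ to $\widetilde R$, and this is small in $L^1$ by \eqref{eq-w-small}. In particular, the results cover the cubic Klein--Gordon equation. For the focusing equation they give non-uniqueness in $C(I;L^3(\R^3))$, a class that does not contain Lindblad's example.
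\end{remark}

\section{Direct problem in $L^4$}\label{sec-direct}

For comparison, we recall the classical uniqueness argument in three dimensions. It uses the estimate of Strichartz \cite{Str},
\begin{equation}\label{eq-strichartz}
\|EF\|_{L^4(\R^{1+3})}\leq C\|F\|_{L^{4/3}(\R^{1+3})}.
\end{equation}

\begin{proposition}\label{prop-unique}
Let $n=3$, and let $u,v\in L^4_{\loc}(I\times\R^3)$ be weak solutions of \eqref{eq-main}. If $u-v$ is supported in $J^+(K)$ for a compact $K\subset I\times\R^3$, then $u=v$.
\end{proposition}

\begin{proof}
The support condition implies that $w=u-v$ satisfies $w=-E\big((u^2+uv+v^2)w\big)$. Suppose that $w=0$ for $t<\tau$, where $\tau\in I$, and let $Q=J^+(K)\cap\{\tau<t<\tau+\epsilon\}$. By causality of $E$, estimate \eqref{eq-strichartz} and H\"older's inequality,
\[
\|w\|_{L^4(Q)}\leq C\big(\|u\|_{L^4(Q)}^2+\|v\|_{L^4(Q)}^2\big)\|w\|_{L^4(Q)}.
\]
For small $\epsilon$ this forces $w=0$ on $Q$. Hence the supremum of such times $\tau$ is the right end of $I$.
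\end{proof}

Thus, if $n=3$ and the solution $v$ in Theorem \ref{thm-branch} belongs to $L^4_{\loc}$, then none of the solutions $u_k$ does. By the Sobolev embedding, their energy is not locally bounded.

\end{document}
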